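\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{\textbf{Nowhere Regular Solutions of the Nonconvex $G$-Heat Equation and the Limits of Partial Regularity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stein's method under nonlinear expectations rests on bounds for the second spatial derivatives of the $G$-heat semigroup. In one dimension these derivatives are Lipschitz, whether or not $G$ is convex. We show that in high dimensions they can be unbounded on every open set. For $d\ge100$ we construct a uniformly elliptic $G$ and a quartic polynomial whose evolution is nowhere $C^{1,1}$ at every positive rational time. We also construct a nowhere $C^{1,1}$ solution of a uniformly elliptic equation $G(D^2u)=0$. For smooth $G$ we obtain singular sets of Hausdorff dimension arbitrarily close to $d$. Thus the differentiability assumption in the partial regularity theorem of Armstrong, Silvestre and Smart cannot be removed, and its codimension bound cannot be made independent of the ellipticity.
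\end{abstract}

\textbf{Keywords}: $G$-heat equation; nonlinear expectation; Isaacs equation; partial regularity; singular set

\textbf{MSC classification}: 35K55; 35J60; 35B65; 60G65

\section{Introduction and main results}

The limit in Peng's central limit theorem \cite{Peng2008} is described by the $G$-heat equation, and Stein's method converts regularity for this equation into a rate of convergence. Song \cite{Song2020} obtained a rate from the H\"older continuity of second derivatives, which the Evans--Krylov theory supplies for convex $G$ \cite{Evans,Krylov1982,Wang}. In \cite{Song2026} he proved that in one dimension the second derivative is Lipschitz at positive times, and deduced the rate $(1+\log n)/\sqrt n$. The proof of that Lipschitz estimate needs only that the slope of $G$ lies between two positive constants. It therefore applies also to the nonconvex generators of nonlinear expectations dominated by a sublinear one; see \cite[Chapter 3]{Peng2019} and \cite{LiHu} for these expectations and their limit theorems. We ask how much of this regularity remains in higher dimensions.

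For convex $G$ the second derivatives are H\"older continuous but need not be Lipschitz \cite{CS,FR}. Without convexity, Nadirashvili and Vl\u adu\c t \cite{NV2007,NV2008} found stationary solutions that are not $C^2$, and then solutions that are not $C^{1,1}$. Nonclassical solutions exist in dimension five \cite{NTV}, and Silvestre \cite{Silvestre} gave a parabolic example in two space dimensions. These singularities are isolated points.

One may therefore hope that solutions are regular outside a small closed set. Armstrong, Silvestre and Smart \cite{ASS} proved this when $G$ is $C^1$ with uniformly continuous derivative: stationary solutions are $C^{2,\alpha}$ outside a closed set of Hausdorff dimension at most $d-\varepsilon$, where $\varepsilon>0$ depends on $d$ and the ellipticity. Daniel \cite{Daniel} proved the parabolic version, and Guti\'errez and Huang \cite{GH} have recently treated certain nondifferentiable operators. Two questions have, to our knowledge, remained open. Does partial regularity hold for every uniformly elliptic $G$? For smooth $G$, is the codimension of the singular set bounded below independently of the ellipticity? We answer both in the negative.

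Let $\Sym^d$ be the space of symmetric $d\times d$ matrices, with the Frobenius norm. For $\Lambda>1$ define the sublinear generator
\[
\PP_\Lambda(M)=\max\{\tr(aM):\Lambda^{-1}\Id\le a\le\Lambda\Id\}
=\Lambda\tr M^+-\Lambda^{-1}\tr M^- .
\]
We call $G:\Sym^d\to\R$ \emph{uniformly elliptic} if $G(0)=0$ and, for some $\Lambda$,
\begin{equation}\label{eq:dom}
G(M)-G(N)\le\PP_\Lambda(M-N),\qquad M,N\in\Sym^d .
\end{equation}
This is Peng's domination condition with nondegenerate covariances. Each such $G$ is an Isaacs operator, since $G(M)=\inf_N[G(N)+\PP_\Lambda(M-N)]$. For a polynomial $\phi$, the problem
\begin{equation}\label{eq:pde}
u_t-G(D^2u)=0,\qquad u(0,x)=\phi(x),
\end{equation}
has at most one viscosity solution of polynomial growth \cite[Appendix C]{Peng2019}. Its value $u(t,x)$ is the nonlinear expectation of $\phi(x+B_t)$ for the associated Brownian motion $B$. A function is \emph{nowhere $C^{1,1}$} if there is no nonempty open set on which it is of class $C^{1,1}$.

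\begin{theorem}[Failure of partial regularity]\label{thm:main}
Let $d\ge100$.
\begin{enumerate}
\item[(a)] There are a uniformly elliptic $G$ and a polynomial $\phi$ of degree four such that the solution $u(t,\cdot)$ of \eqref{eq:pde} is nowhere $C^{1,1}$ for every rational $t>0$.
\item[(b)] There are a uniformly elliptic $G$ and a viscosity solution of $G(D^2u)=0$ in $\R^d$ which is nowhere $C^{1,1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Large singular sets for smooth operators]\label{thm:dim}
Let $d\ge100$ and $\varepsilon>0$. There are a uniformly elliptic $G\in C^\infty(\Sym^d)$, whose derivatives of each positive order are bounded, a viscosity solution of $G(D^2u)=0$ in the unit ball, and a relatively closed set $\Sigma$ with
\[
\dim_H\Sigma\ge d-\varepsilon,
\]
such that $u$ is smooth off $\Sigma$ and is not $C^{1,1}$ in any neighbourhood of any point of $\Sigma$.
\end{theorem}

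As in \cite{NV2007}, we construct the function first. If the difference of any two of its Hessians is uniformly indefinite, the function solves a uniformly elliptic equation. The earlier elliptic examples obtain this property from exceptional algebraic structures. We obtain it by successive perturbations at smaller and smaller scales, in the spirit of convex integration and of the nowhere regular solutions of elliptic \emph{systems} found by M\"uller and \v Sver\'ak \cite{MS}. The variables are divided into blocks. Each perturbation changes the Hessian by an amount of order one in a few blocks. The remaining blocks record the position in traceless matrices, and this keeps all differences indefinite. The perturbation also writes a finer record for later use, so the roles of the blocks can rotate indefinitely. One auxiliary step, Lemma \ref{lem:flex}, is an instance of the local flexibility principle of Gromov \cite{Gromov}; see also \cite{BH}. We prove it directly.

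\section{A multiscale perturbation of a cubic}

It suffices to take $d=100$. In higher dimensions, let the solution be independent of the extra variables and add their Laplacian to $G$.

We treat the two equations together. In the parabolic case $z=(t,x)$. In the stationary case $z=x$, and all $t$-derivatives are read as zero. Throughout, $D^2$ is the Hessian in $x$, while $D_z$ differentiates in all variables.

\subsection{Indefinite matrices}

Put
\[
\iota(M)=\min\{\lambda_{\max}(M),\lambda_{\max}(-M)\},\qquad
\QQ_\Lambda(M,p)=\PP_\Lambda(M)-p .
\]
A symmetric matrix $B$ is \emph{balanced} if $|\tr B|\le|B|/2$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[(a)] If $B$ is balanced and is either $M$ or a diagonal block of $M$, then $\iota(M)\ge|B|/400$.
\item[(b)] If $\iota(M)\ge\theta|M|$, $0<\theta\le1$ and $\Lambda\ge11/\theta$, then $\PP_\Lambda(\pm M)\ge|M|$.
\item[(c)] Let $\Gamma\subset\Sym^d\times\R$ be nonempty, with $\QQ_\Lambda(J-J')\ge0$ for all $J,J'\in\Gamma$. Then
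\[
G(M)=\inf_{(A,p)\in\Gamma}\,[\,p+\PP_\Lambda(M-A)\,]
\]
is finite, satisfies \eqref{eq:dom}, and $G(A)=p$ for $(A,p)\in\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply
$|B|\le\tr B^++\tr B^-\le200\lambda_{\max}(B)^++|\tr B|$
to $\pm B$. For (b), use $\tr M^\pm\le10|M|$. For (c), if $(A,p),(A',p')\in\Gamma$, then
\[
p'\le p+\PP_\Lambda(A'-A)\le p+\PP_\Lambda(M-A)+\PP_\Lambda(A'-M).
\]
This gives finiteness and $G(A')=p'$. Subadditivity of $\PP_\Lambda$ gives \eqref{eq:dom}.
\end{proof}

\subsection{The cubic polynomials}

Split the space of $z$ as $E_0\oplus\dots\oplus E_6\oplus E_*$. Each of $E_0,\dots,E_6$ consists of $12$ spatial coordinates, and these blocks are indexed modulo $7$. The block $E_*$ consists of the remaining $16$ spatial coordinates $x^*$ and, in the parabolic case, of $t$. We write $z^i$ for the component in $E_i$, and $\Sym_*$ for the matrices supported in the $x^*$ block.

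Identify $E_j$ with $\mathbb C^6$ and let $h_j(\zeta)=\operatorname{Re}\sum_k\zeta_k^3$. The linear map $L_{jj}v=D^2h_j(v)$ is injective and has traceless values. The traceless symmetric matrices on $E_j$ form a space of dimension $77=5\cdot12+17$. We can therefore choose further linear maps $L_{ji}$ from $E_i$ into this space, for $i\in\{j\pm1,j\pm2,*\}$, so that
\begin{equation}\label{eq:inj}
(v^i)\longmapsto\sum_iL_{ji}v^i
\quad\text{is injective on }E_{j-2}\oplus\dots\oplus E_{j+2}\oplus E_* .
\end{equation}
Put $q_{jj}=h_j(z^j)$ and $q_{ji}=\frac12(L_{ji}z^i)z^j\cdot z^j$ for $i\ne j$. The only nonzero diagonal block of $D^2q_{ji}$ is the $j$th, and it equals $L_{ji}z^i$. For $m\in\mathbb Z$ define
\[
I_m=\{m,m+1,m+2,*\},\qquad
g_m=\sum_{i\in I_m}q_{mi}+q_{m+1,m}+q_{m+2,m}.
\]
The cubic $g_m$ depends only on $z^{I_m}\in E_{I_m}:=\bigoplus_{i\in I_m}E_i$, and $g_{m+7}=g_m$.

A \emph{state} at stage $m$ is a vector $\xi=(\xi_l)_{m-7\le l\le m-1}$ with $\xi_l\in E_{I_l}$. Set
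\[
\LL\xi=\sum_lD^2g_l(\xi_l).
\]
All diagonal blocks of $\LL\xi$ are traceless, and its $*$ block vanishes. By \eqref{eq:inj}, with indices taken modulo $7$,
\begin{equation}\label{eq:read}
|(\LL\xi)_{jj}|\ge c\,\bigl(|\xi_j|+|\xi_{j-1}^{\,j-1}|+|\xi_{j-2}^{\,j-2}|\bigr).
\end{equation}
In particular, $\LL$ is injective.

Let $K$ be large, and put
\[
r_m=K^{-m},\qquad \kappa_m=\frac{K^m}{1-K^{-7}},\qquad
T=\sum_{l=-6}^0\kappa_lg_l .
\]
Thus $K^m\le\kappa_m\le2K^m$ and $\kappa_m=\kappa_{m-7}+K^m$. At stage $m$, let $l(i)$ be the largest $l<m$ with $i\in I_l$. The \emph{position recorded by} $\xi$ is the point $X_m(\xi)$ with components
\[
X_m(\xi)^i=\xi^{\,i}_{l(i)}/\kappa_{l(i)} .
\]

\subsection{The recursion}\label{sec:rec}

Let $R\ge2$; its value is fixed at the end of this subsection. Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Take also a smooth $\psi:[0,\infty)\to[0,1]$ and $\beta=\beta(R)>0$ such that
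\[
\psi=1\text{ on }[0,10\beta],\qquad \psi=0\text{ on }[1/R,\infty),\qquad
s|\psi'(s)|+s^2|\psi''(s)|\le1/R .
\]
A slowly varying function of $\log s$ has these properties. We assume $\beta K\ge2$. Define widths and boxes by
\[
s_i^m=r_m\quad(i\in I_m),\qquad
s^m_{m-k}=(\beta K)^kr_m\quad(1\le k\le4),\qquad
S_m=\{z:|z^i|\le s_i^m\text{ for all }i\}.
\]
Then $s_i^m=\beta s_i^{m-1}$ for $i\notin I_m$, and $s_i^m\le\beta s_i^{m-1}/2$ for $i\in I_m$.

Let $C_1,C_2,\dots\in\Sym_*$ satisfy $|C_m|\le R$. Let $\gamma$ be the polygonal path with $\gamma(0)=0$ and $\gamma'=C_m$ on $(m-1,m)$. The basic perturbation is
\[
w_m(z)=\prod_i\chi\Bigl(\frac{|z^i|}{s_i^m}\Bigr)
\Bigl[K^mg_m(z)+\frac12\psi\Bigl(\frac{|z^*|}{r_m}\Bigr)C_mx\cdot x\Bigr].
\]
It is supported in $S_m$, and all its cutoffs equal $1$ on $10\beta S_m$. We use two choices of a finite set $Y_m\subset E_{I_m}$.
\begin{itemize}
\item In the \emph{simple case}, $Y_m=\{0\}$.
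\item In the \emph{branching case}, $Y_m$ consists of all $y\in E_{I_m}$ with coordinates in $3r_m\mathbb Z$ and $|y^i|\le\beta s_i^{m-1}/2$ for $i\in I_m$.
\end{itemize}
In both cases the boxes $y+S_m$ are disjoint and lie in $\beta S_{m-1}$. Put $W_m=\sum_{y\in Y_m}w_m(\cdot-y)$.

The function $r_m^{-2}w_m$ is a smooth function of the variables $z^i/s_i^m$, with bounds independent of $K$ and $m$. Hence, for $k\le3$ and derivatives taken in blocks $i_1,\dots,i_k$,
\begin{equation}\label{eq:aniso}
|\partial_{i_1}\cdots\partial_{i_k}W_m|\le
\frac{C(R)\,r_m^2}{s^m_{i_1}\cdots s^m_{i_k}} .
\end{equation}
Moreover,
\begin{equation}\label{eq:counter}
D_z^2W_m(z)=\lambda C_m+O(1)\quad\text{for some }\lambda=\lambda(z)\in[0,1],
\end{equation}
where the constant is independent of $R$ and $K$. Indeed, $f=\frac12\psi(|z^*|/r_m)C_mx\cdot x$ is supported in $|z^*|\le r_m/R$, and
\[
|f|\le r_m^2,\qquad |D_zf|\le Cr_m,\qquad D_z^2f=\psi C_m+O(1).
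\]
Since every $s_i^m\ge r_m$, the product rule gives \eqref{eq:counter}.

We now construct smooth functions $u_m$ and \emph{cells of generation $m$}. On each cell,
\begin{equation}\label{eq:cell}
D^2u_m(z)=\gamma(m)+\LL\xi(z),\qquad
\xi_l(z)-\kappa_lz^{I_l}\text{ is constant}\quad(m-6\le l\le m).
\end{equation}
Thus $X_{m+1}(\xi(z))=z-e$ for a point $e$, the \emph{centre} of the cell. We call $e+\beta S_m$ its \emph{active box}. The induction hypothesis is that the active box lies in the cell, and that on the active box
\begin{equation}\label{eq:state}
|\xi_l^i|\le2\beta\quad\text{for all }l,i .
\end{equation}

Start with $u_0=T$. The only cell of generation $0$ is the whole space, with $\xi_l=\kappa_lz^{I_l}$ and centre $0$. The bound \eqref{eq:state} holds because $s_i^0\le r_l$ whenever $l\le0$ and $i\in I_l$.

In each cell of generation $m-1$, with centre $e$, put
\[
u_m=u_{m-1}+W_m(\cdot-e),
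\]
and put $u_m=u_{m-1}$ elsewhere. The new cells are the boxes $e+y+10\beta S_m$, $y\in Y_m$. On such a box \eqref{eq:cell} holds, with the component $\xi_{m-7}$ replaced by
\[
\xi_m(z)=\xi_{m-7}(z)+K^m(z-e-y)^{I_m}.
\]
The new centre $e'$ agrees with $e+y$ in the blocks outside $I_m$. In the blocks of $I_m$ it is the zero of $\xi_m$. By \eqref{eq:state} at $e+y$, it differs from $e+y$ by at most $2\beta r_m$ in each of these blocks. Consequently
\begin{equation}\label{eq:nested}
e'+\beta S_m\subset e+y+3\beta S_m .
\end{equation}
On the new active box, $|\xi_m^i|\le\kappa_m\beta r_m\le2\beta$. The other components inherit \eqref{eq:state}. This completes the induction. In the simple case every centre is $0$, and on the cell of generation $m$,
\[
u_m=\sum_{l=m-6}^m\kappa_lg_l+\tfrac12\gamma(m)x\cdot x .
\]

For $m\ge1$, let $\Omega_m$ be the union of the active boxes of generation $m-1$. It is compact, contains the support of $u_m-u_{m-1}$, and contains $\Omega_{m+1}$ in its interior. Fix $n\ge1$. The \emph{level} of $z$ is the largest $m\le n$ with $z\in\Omega_m$, and is $0$ if $z\notin\Omega_1$.

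By \eqref{eq:counter} and \eqref{eq:state}, each point of level $m\ge1$ has a parameter $\tau(z)\in[m-1,m]$ such that
\begin{equation}\label{eq:tube}
|D^2u_n(z)-\gamma(\tau(z))|\le C_0,
\end{equation}
where $C_0\ge1$ is an absolute constant. In the simple case the same bounds give
\begin{equation}\label{eq:mixed}
|D_z\partial_tu_n|\le C_0\quad\text{on }\Omega_1 .
\end{equation}
At level $0$ we put $\tau(z)=0$. We now fix $R=1000C_0$. For the rest of this section, $C$ and $c$ are absolute constants.

\subsection{The two-point estimate}

For a state $\xi$ at stage $m$, define
\[
\Phi_m(\xi)=\LL\xi+D^2W_m(X_m(\xi)).
\]
The following estimate is the reason for the choice of blocks and scales.

\begin{lemma}\label{lem:two}
For every sufficiently large $K$ there is $\theta=\theta(K)>0$ with the following property. Let $\xi,\xi'$ be states at stage $m$, and put
\[
\nu=\max_i\frac{|X_m(\xi-\xi')^i|}{s_i^m},\qquad
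M=\Phi_m(\xi)-\Phi_m(\xi')-E .
\]
Suppose that either $E=0$, or $\nu\ge\beta$ and $E$ is a value of $D^2W_{m+1}$. Then
\[
\iota(M)\ge\theta\,\bigl(|M|+|\xi-\xi'|+\nu\bigr).
\]
\end{lemma}
\begin{proof}
After a dilation and a cyclic relabelling of the blocks, we may take $m=0$. Write $s_i=s_i^0$. The blocks $-1,-2,-3$ lie outside $I_0\cup I_1$. For each of these three values of $j$, \eqref{eq:aniso} gives
\begin{equation}\label{eq:error}
|M_{jj}-(\LL(\xi-\xi'))_{jj}|\le C\nu s_j^{-2}.
\end{equation}
For the term $E$ we have used $s_j^1=\beta s_j$ and $\nu\ge\beta$. Since all $s_i\ge1$, we also have
\begin{equation}\label{eq:rough}
|M-\LL(\xi-\xi')|\le C\nu .
\end{equation}

Let $i$ attain the maximum that defines $\nu$, and choose $j$ from the following table.
\[
\begin{array}{c|cccc}
i&0,\,1,\,*&2\equiv-5&-1,\,-2,\,-3&3\equiv-4\\ \hline
l(i)&-1&-5&i&-4\\
j&-1&-3&i&-3\\
K^{l(i)}s_i&K^{-1}&K^{-5}&\beta^{|i|}&\beta^4\\
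s_j^{-2}&(\beta K)^{-2}&(\beta K)^{-6}&(\beta K)^{-2|i|}&(\beta K)^{-6}
\end{array}
\]
In each column, the component $\xi^i_{l(i)}$ occurs on the right of \eqref{eq:read} for the chosen $j$. Hence
\[
|(\LL(\xi-\xi'))_{jj}|\ge cK^{l(i)}s_i\nu .
\]
The last two rows show that $K^{l(i)}s_i\ge cKs_j^{-2}$. The block $(\LL(\xi-\xi'))_{jj}$ is traceless, so \eqref{eq:error} shows that $M_{jj}$ is balanced when $K$ is large. By Lemma \ref{lem:alg}(a),
\[
\iota(M)\ge cK^{-5}\nu .
\]

Let $C_1'$ be a large absolute constant. If $|\xi-\xi'|\le C_1'\nu$, then \eqref{eq:rough} gives $|M|\le C\nu$, and the assertion follows. If $|\xi-\xi'|>C_1'\nu$, then \eqref{eq:rough} and the injectivity of $\LL$ show that $M$ is balanced and that $|M|\ge c|\xi-\xi'|$. Lemma \ref{lem:alg}(a) applies again.
\end{proof}

Let $1\le m\le n$. We say that $z$ has \emph{type $m$} if it has level $m$, or if it has level $m-1$ and lies in a cell of generation $m-1$. At such a point,
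\begin{equation}\label{eq:type}
D^2u_n(z)=\gamma(m-1)+\Phi_m(\xi(z)).
\end{equation}
We call a parameter interval \emph{straight} if, for some matrix $Z$ of norm one, $|\gamma'-RZ|\le R/2$ and $|\tr\gamma'|\le R/10$ almost everywhere on it.

\begin{proposition}\label{prop:cascade}
For every sufficiently large $K$ there is $\theta\in(0,1/400]$, independent of $n$ and of the $C_m$, with the following properties. Suppose that the levels of $z,z'$ differ by at most one, or that $\tau(z),\tau(z')$ lie in a common straight interval. Put $M=D^2u_n(z)-D^2u_n(z')$.
\begin{enumerate}
\item[(a)] $\iota(M)\ge\theta|M|$.
\item[(b)] In the simple case, $|M|\ge\theta|z-z'|$.
\item[(c)] If $z'$ has level $m\ge1$, while $z$ has level at most $m$ and is not of type $m$, then $|M|\ge\theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that the level of $z$ is at most that of $z'$. In the simple case, the states at any stage $m\ge1$ satisfy $|\xi(z)-\xi(z')|\ge cK^{-6}|z-z'|$.

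If the two points have a common type, apply \eqref{eq:type} and Lemma \ref{lem:two} with $E=0$. This covers equal levels, and also the levels $0$ and $1$.

Next let $z$ have level $m\ge1$ and lie in no cell of generation $m$, and let $z'$ have level $m+1$. By \eqref{eq:nested}, $X_m(\xi(z'))\in y+3\beta S_m$ for some $y\in Y_m$. On the other hand, $X_m(\xi(z))\notin y+10\beta S_m$. This is true even when the points lie in different cells of generation $m-1$, because $Y_m$ is the same in every cell. Therefore $\nu\ge7\beta$. Lemma \ref{lem:two} applies, with $E$ the contribution of $W_{m+1}$ at $z'$, and gives all three assertions.

Finally let the levels differ by at least two, so that $\Delta=\tau(z')-\tau(z)\ge1$. Put $N=\gamma(\tau(z))-\gamma(\tau(z'))$, and add $D^2T(z)$ to $N$ if $z$ has level $0$. The added matrix is traceless and orthogonal to $\Sym_*$. Straightness and \eqref{eq:tube} give
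\[
|N|\ge R\Delta/2,\qquad |\tr N|\le R\Delta/10,\qquad |M-N|\le R/500 .
\]
Hence $M$ is balanced and $|M|\ge|N|/2\ge R/4$. This proves (a) and (c). For (b), use that $\Omega_1$ is bounded and, at level $0$, that $|N|\ge|D^2T(z)|\ge cK^{-6}|z|$.
\end{proof}

\section{Creating a large Hessian at a prescribed point}

In this section we use the simple case. Fix $K$ and $\theta$ as in Proposition \ref{prop:cascade}, decreasing $\theta$ so that $|D^2T(v)|\ge\theta|v|$. Put
\[
\Lambda=11/\theta,\qquad \PP=\PP_\Lambda,\qquad \QQ=\QQ_\Lambda,\qquad Ju=(D^2u,u_t).
\]
By Lemma \ref{lem:alg}, $\PP(\pm M)\ge|M|$ whenever $\iota(M)\ge\theta|M|$, and in particular whenever $M$ is traceless. The constant $\Lambda$ will not change again.

\subsection{Admissible functions}

In the stationary case put $U=T$ and $O=\R^d\setminus\{0\}$. In the parabolic case put $O=\{t>0\}$. The function $q=\partial_tT$ is then a harmonic quadratic form in $z^0,\dots,z^6$. Choose a harmonic quadratic form $Q(x^*)$ with $|D^2Q|=2$, and set
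\[
U(t,x)=T(t+Q(x^*),x)=T(t,x)+Q(x^*)q(x).
\]
The matrix $D^2U$ is traceless. Its diagonal blocks $0,\dots,6$ determine $x$ and $t+Q(x^*)$ linearly, and its $*$ block is $U_tD^2Q$. Thus in both cases $z\mapsto D^2U(z)$ is a proper injective immersion, and
\begin{equation}\label{eq:back}
\QQ\bigl(JU(z)-JU(z')\bigr)\ge\tfrac12|D^2U(z)-D^2U(z')| .
\end{equation}
Since $JU(0)=0$, for every $J\in\Sym^d\times\R$ we have
\begin{equation}\label{eq:far}
\QQ\bigl(\pm(J-JU(z))\bigr)\ge\tfrac12|D^2U(z)|-C|J| .
\end{equation}
The right side tends to infinity with $|z|$. This takes care of distant points in all the compactness arguments below.

We call $u$ \emph{admissible} if $u-U\in C_c^\infty(O)$ and
\begin{align}
\QQ\bigl(Ju(z)-Ju(z')\bigr)&>0&&\text{for all }z\ne z',\label{eq:A1}\\
\PP\bigl(\partial_vD^2u(z)\bigr)&>|\partial_vu_t(z)|&&\text{for all }z\text{ and all }v\ne0 .\label{eq:A2}
\end{align}
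The function $U$ is admissible. For each admissible $u$ there is $c>0$ such that
\begin{equation}\label{eq:margin}
\QQ\bigl(Ju(z)-Ju(z')\bigr)\ge c\,|D^2u(z)-D^2u(z')|\quad\text{for all }z,z' .
\end{equation}
On bounded sets this follows by compactness, using \eqref{eq:A2} near the diagonal and \eqref{eq:A1} away from it. The remaining pairs are covered by \eqref{eq:back} and \eqref{eq:far}.

\begin{lemma}\label{lem:flex}
Let $u$ be admissible and $z_0\in O$. After an arbitrarily small change of $u$ in the uniform norm, we may assume that $u$ is admissible and that, on an open ball $B_0\subset O$ centred at $z_0$,
\begin{equation}\label{eq:normal}
u=P+\sigma T(\cdot-z_0),\qquad |D_zu_t|\le\theta\sigma/4,
\end{equation}
where $P$ is a quadratic polynomial and $\sigma>0$.
\end{lemma}
\begin{proof}
Let $P$ be the Taylor polynomial of degree two of $u$ at $z_0$, and put $\omega(v)=\partial_vu_t(z_0)$. Consider the open cone of cubic forms $S$ such that $\PP(D^2S(v))>0$ for all $v\ne0$. By \eqref{eq:A2}, the cubic Taylor term of $u$ at every point belongs to this cone. At the origin this term is $T$. Hence the cubic term $S^0$ at $z_0$ is joined to $T$ by a path in the cone.

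Move first from $S^0$ to $\sigma S^0$ along the ray, and then follow $\sigma$ times this path. For large $\sigma$ we obtain a compact path from $S^0$ to $\sigma T$ on which
\[
\PP(D^2S(v))\ge|\omega(v)|+c_0|v|,\qquad c_0>0 .
\]
We also require $|\omega|\le\theta\sigma/8$.

Suppose that the current admissible function has Taylor expansion $P+S(\cdot-z_0)$ up to order three, with $S$ on the path. Let $S'$ be a point of the path with $|S'-S|\le c_1$, and add
\[
\chi(|z-z_0|/\rho)\,(S'-S)(z-z_0).
\]
The added term has third derivatives at most $Cc_1$, and its derivatives of order at most two are $O(\rho)$. Fix a sufficiently small ball $B'$ around $z_0$, and then take $\rho$ small. On $B'$, the new values of $\partial_vD^2u$ and $\partial_vu_t$ are within $Cc_1|v|$ of $D^2S(v)$ and $\omega(v)$. If $c_1$ is small in terms of $c_0$ and $\Lambda$, this proves \eqref{eq:A2} on $B'$. Integration along segments proves \eqref{eq:A1} for pairs in $B'$.

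For pairs with one point within $\rho$ of $z_0$ and the other outside $B'$, the left side of \eqref{eq:A1} had a positive lower bound independent of small $\rho$. It changes by $O(\rho)$. All other pairs are unaffected. Thus the new function is admissible.

The step $c_1$ is fixed, so finitely many steps reach $\sigma T$. Finally subtract $\chi(|z-z_0|/\rho)$ times the Taylor remainder after order three. This term is $O(\rho)$ in $C^3$, so the same argument applies. On a sufficiently small ball we obtain \eqref{eq:normal}.
\end{proof}

\subsection{A path in matrix space}

The next lemma gives a route along which the Hessian can travel far while staying compatible with all existing values of $Ju$.

\begin{lemma}\label{lem:curve}
Let $u$ be admissible and satisfy \eqref{eq:normal}. Put $J_0=Ju(z_0)=(M_0,p_0)$, and let $N>0$. There are $\ell,s_1>0$ and a Lipschitz curve $H:[0,\ell]\to\Sym_*$, with $H(0)=0$ and $|H(\ell)|\ge N$, such that:
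\begin{enumerate}
\item[(a)] almost everywhere $|H'|\le1$ and $|\tr H'|\le1/10$, and on each interval of length $2s_1$ the derivative $H'$ stays within $1/2$ of some matrix of norm one;
\item[(b)] $\PP(H(s)-H(s'))>0$ for $s\ne s'$;
\item[(c)] $\QQ\bigl(\pm(J_0+(H(s),0)-Ju(z))\bigr)>0$ for $(s,z)\ne(0,z_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Id_*$ be the identity of the $x^*$ block. The traceless matrices of norm one in $\Sym_*$ form a sphere of dimension $134$. Take the traceless part of the $*$ block of $D^2u(z)-M_0$ and normalize it where it is nonzero. This is a smooth map into that sphere from a manifold of dimension at most $101$, so it omits some point $Z$. Therefore
\begin{equation}\label{eq:avoid}
M_0+sZ+b\,\Id_*\ne D^2u(z)\qquad(s>0,\ b\in\R,\ z\text{ arbitrary}).
\end{equation}

We first examine the start of the route. Let $A\in\Sym_*$ be traceless, and write $J_0+(A,0)-Ju(z)=(M,p)$. For $z\in B_0$, the matrix $M=A-\sigma D^2T(z-z_0)$ is an orthogonal sum of traceless matrices. Hence $|M|\ge|A|$ and, by \eqref{eq:normal}, $|M|\ge\sigma\theta|z-z_0|\ge4|p|$. For $z\notin B_0$ and $A=0$, the quantities $\QQ(\pm(M,p))$ are bounded below by a positive constant and satisfy \eqref{eq:margin}. It follows that there are $s_0,c>0$ such that, for $|A|\le2s_0$ and all $z$,
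\begin{equation}\label{eq:root}
\QQ(\pm(M,p))\ge c|M|,\qquad M\ne0\text{ unless }(A,z)=(0,z_0).
\end{equation}

Let $\Gamma$ consist of all values of $Ju$ and the segment $J_0+([0,s_0]Z,0)$. By \eqref{eq:margin} and \eqref{eq:root}, it satisfies the hypothesis of Lemma \ref{lem:alg}(c) for some $\Lambda'\in(1,\Lambda)$. Let $G'$ be the resulting function. There is $c'>0$ with $\PP(M)-\PP_{\Lambda'}(M)\ge c'|M|$. Hence any two points of the graph of $G'$ satisfy
\begin{equation}\label{eq:graph}
\QQ\bigl((M,p)-(M',p')\bigr)\ge c'|M-M'| .
\end{equation}
By uniform ellipticity, the equation $G'(M_0+sZ+f(s)\Id_*)=p_0$ defines a Lipschitz function $f$ on $[0,\infty)$, and $f=0$ on $[0,s_0]$. Put $B(s)=sZ+f(s)\Id_*$.

The curve $B$ may have a large trace derivative, so we wind a thin helix around it. Diagonalize $Z$, and choose orthonormal $Z_1,Z_2\in\Sym_*$ with zero diagonal in the same basis. Choose $\delta>0$ with $\delta\operatorname{Lip}(B)\le1/100$. For $0<\eta\le s_0/2$ and $0\le s\le\ell:=N/\delta$, put
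\[
H(s)=B(\delta s)+\eta\Bigl[\Bigl(\cos\frac{9s}{10\eta}-1\Bigr)Z_1+\sin\frac{9s}{10\eta}\,Z_2\Bigr].
\]
The component of $H(s)$ along $Z$ is $\delta s$, so $|H(\ell)|\ge N$. Differentiation gives (a) with $2s_1=\eta/4$.

For a diagonal matrix, the maximum defining $\PP$ is attained at a diagonal $a$. Adding a matrix with zero diagonal therefore cannot decrease $\PP$. By \eqref{eq:graph},
\[
\PP(H(s)-H(s'))\ge\PP(B(\delta s)-B(\delta s'))>0\qquad(s\ne s'),
\]
which is (b).

If $\delta s\le s_0$, then $H(s)$ is traceless and has norm at most $2s_0$. In this range (c) follows from \eqref{eq:root}. If $s_0\le\delta s\le N$, then \eqref{eq:avoid}, \eqref{eq:graph} and compactness give a positive lower bound in (c) with $B(\delta s)$ in place of $H(s)$. This bound is independent of $\eta$. Since $|H(s)-B(\delta s)|\le2\eta$, a small $\eta$ gives (c).
\end{proof}

\subsection{Insertion of the perturbation}

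\begin{proposition}\label{prop:insert}
Let $u$ be admissible, $z_0\in O$, and $k,\varepsilon>0$. There is an admissible $\tilde u$ with
\[
\|\tilde u-u\|_\infty\le\varepsilon,\qquad |D^2\tilde u(z_0)|\ge k .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:flex} we may assume \eqref{eq:normal}. Take $H$ from Lemma \ref{lem:curve} with $N=k+|M_0|$. For a large integer $n$, put
\[
h=\frac\ell n,\qquad a=\frac h{\sigma R},\qquad
C_m=\frac{H(mh)-H((m-1)h)}{\sigma a}\quad(1\le m\le n).
\]
Then $|C_m|\le R$. Let $u_n$ be the function of Section \ref{sec:rec} in the simple case, and define
\[
\tilde u(z)=u(z)+\sigma a^3(u_n-T)\Bigl(\frac{z-z_0}a\Bigr).
\]
In what follows, the constants in $O(a)$ are independent of $n$.

The change is supported in $\Omega=z_0+a\Omega_1$, which lies in $B_0$ for large $n$. Its uniform norm is $O(a^3)$, by \eqref{eq:aniso}. On $B_0$,
\[
D^2\tilde u(z)=M_0+\sigma a\,D^2u_n\Bigl(\frac{z-z_0}a\Bigr),
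\qquad\text{and in particular}\quad D^2\tilde u(z_0)=M_0+H(\ell).
\]
By \eqref{eq:mixed} and \eqref{eq:normal}, $|D_z\tilde u_t|\le\theta\sigma/2$ on $B_0$ for large $n$. Give $z$ the level of $(z-z_0)/a$ and the parameter $s(z)=h\tau((z-z_0)/a)$. By \eqref{eq:tube},
\begin{equation}\label{eq:follow}
J\tilde u(z)=J_0+(H(s(z)),0)+O(a)\qquad(z\in\Omega).
\end{equation}
It remains to verify admissibility.

Let $z,z'\in B_0$ be distinct, with $|s(z)-s(z')|\le s_1$. If $2h\le s_1$, Lemma \ref{lem:curve}(a) shows that the corresponding values of $\tau$ lie in a straight interval. By Proposition \ref{prop:cascade},
\[
\PP\bigl(D^2\tilde u(z)-D^2\tilde u(z')\bigr)\ge\theta\sigma|z-z'|
\ge2|\tilde u_t(z)-\tilde u_t(z')| .
\]
This gives \eqref{eq:A1} for such pairs. Points sufficiently close to a given point have a level within one of its level, and so are among these pairs. Letting $z'\to z$ proves \eqref{eq:A2} on $B_0$. Outside $\Omega$, nothing has changed in \eqref{eq:A2}, and the same holds in \eqref{eq:A1} when both points are outside $\Omega$.

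Up to order, the remaining pairs are of three kinds:
\begin{itemize}
\item $z,z'\in\Omega$ and $|s(z)-s(z')|\ge s_1$;
\item $z\in\Omega$, $s(z)\ge s_1$, and $z'\notin\Omega$;
\item $z\in\Omega$ and $z'\notin B_0$.
\end{itemize}
Replace $J\tilde u$ on $\Omega$ by the main term of \eqref{eq:follow}. By Lemma \ref{lem:curve}(b),(c) and compactness, the left side of \eqref{eq:A1} then has a positive lower bound on all these pairs, in either order, independent of $n$. The error is $O(a)$, so $\tilde u$ is admissible for large $n$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Nowhere regular solutions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enumerate the points of $O$ with rational coordinates as $z_1,z_2,\dots$. Starting from $v_0=U$, use Proposition \ref{prop:insert} to construct admissible functions $v_k$ with $|D^2v_k(z_k)|\ge k$. After $v_k$ has been chosen, select a spatial vector $e_k$ with $0<|e_k|<1/k$ and
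\[
|v_k(z_k+e_k)+v_k(z_k-e_k)-2v_k(z_k)|\ge\frac k{20}|e_k|^2 .
\]
Make the later changes so small that
\[
\sum_{j>k}\|v_j-v_{j-1}\|_\infty\le|e_k|^2/200\qquad\text{for every }k\ge1 .
\]
Then $v_k$ converges uniformly to a continuous function $u$, the difference $u-U$ is bounded, and
\begin{equation}\label{eq:blow}
|u(z_k+e_k)+u(z_k-e_k)-2u(z_k)|\ge\frac k{40}|e_k|^2 .
\end{equation}

Apply Lemma \ref{lem:alg}(c) to the set of values of $Jv_k$. We obtain $G_k$, satisfying \eqref{eq:dom} with the fixed constant $\Lambda$, such that $\partial_tv_k=G_k(D^2v_k)$. Since $Jv_k(0)=0$, we have $G_k(0)=0$. A subsequence of the $G_k$ converges locally uniformly to a uniformly elliptic $G$. Viscosity solutions are stable under locally uniform convergence of the solutions and the operators \cite[Section 6]{CIL}. Hence $u_t=G(D^2u)$ in the parabolic case, and $G(D^2u)=0$ in the stationary case.

In the parabolic case, $u(0,\cdot)=U(0,\cdot)$ is a polynomial of degree four. Every ball in a time slice with rational $t>0$ contains infinitely many $z_k$, so \eqref{eq:blow} proves (a). In the stationary case every ball contains infinitely many $z_k$, which proves (b).
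\end{proof}

\subsection{Singular sets of almost full dimension}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Use the stationary construction of Section \ref{sec:rec} in the branching case. Take $C_m=RZ$ for all $m$, where $Z\in\Sym_*$ is traceless and has norm one. The whole parameter interval $[0,\infty)$ is straight. Put $\Sigma=\bigcap_m\Omega_m$, and fix an open ball $B$ containing $\Omega_1$.

\emph{Step 1. The function and its singular set.}
Each active box of $\Omega_m$ contains $\#Y_m$ disjoint active boxes of $\Omega_{m+1}$. Counting lattice points gives
\[
\#Y_m\ge c\prod_{i\in I_m}\bigl(\beta s_i^{m-1}/r_m\bigr)^{\dim E_i}.
\]
Since also $s_i^m=\beta s_i^{m-1}$ for $i\notin I_m$, and the boxes $y+S_m$ are disjoint in $\beta S_{m-1}$,
\begin{equation}\label{eq:volume}
c_*\le\frac{|\Omega_{m+1}|}{|\Omega_m|}=\#Y_m\,\frac{|S_m|}{|S_{m-1}|}\le\frac12 .
\end{equation}
The constant $c_*>0$ is independent of $K$.

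The functions $u_m-u_{m-1}$ are supported in $\Omega_m$ and are bounded in $C^2$ uniformly in $m$. By \eqref{eq:volume}, $u_m$ converges in $W^{2,p}(B)$ for every $p<\infty$. Near each point outside $\Sigma$, the limit $u$ coincides with $u_n$ for all large $n$, and so it is smooth there. We assign such a point its level for large $n$. Every neighbourhood of a point of $\Sigma$ contains points of arbitrarily high level. At level $m$, \eqref{eq:tube} gives $|D^2u|\ge R(m-1)-C_0$. Hence $u$ is not $C^{1,1}$ near any point of $\Sigma$.

Let $\mu$ be the probability measure on $\Sigma$ which, for every $m$, gives equal mass to the active boxes of $\Omega_m$. By \eqref{eq:volume}, the mass of such a box is at most $C_Kc_*^{-m}$ times its volume. Its diameter is at most $Cr_{m-5}$. Thus a ball of radius $r\in[r_{m-5},r_{m-6})$ has mass at most
\[
C_Kc_*^{-m}r^d\le C_K'\,r^{\,d-\log(1/c_*)/\log K}.
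\]
By the mass distribution principle, $\dim_H\Sigma\ge d-\varepsilon$ once $K$ is large. Fix such a $K$.

\emph{Step 2. Local defining functions.}
Let $\Gamma=\{D^2u(x):x\in B\setminus\Sigma\}$. By Proposition \ref{prop:cascade}(a) and Lemma \ref{lem:alg}, there is a function $G_0$ which satisfies \eqref{eq:dom} and vanishes on $\Gamma$. We shall replace it by a smooth one.

Let $A\in\Gamma$ and $\rho<\theta/4$. Consider the points whose Hessians lie in the ball $B_{2\rho}(A)$. By Proposition \ref{prop:cascade}(c), their levels differ by at most one. If the largest level is $m\ge1$, they all have type $m$; if it is $0$, they all have type $1$. Thus, for a single $m$, the set $\Gamma\cap B_{2\rho}(A)$ lies on the image of $\gamma(m-1)+\Phi_m$. The states involved are bounded independently of $A$.

By Lemma \ref{lem:two}, $\Phi_m$ is a smooth proper embedding, and its tangent spaces contain no nonzero semidefinite matrix. By separation of convex sets, each tangent space is orthogonal to a positive definite matrix. Near any of its points, the image is therefore contained in the zero set of a smooth function with positive definite gradient.

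By scaling, $\Phi_m$ depends only on $m$ modulo $7$, so compactness makes this construction uniform. After decreasing $\rho$, we obtain for each $A\in\Gamma$ a smooth function $f_A$ on $B_{2\rho}(A)$ such that
\[
f_A=0\text{ on }\Gamma\cap B_{2\rho}(A),\qquad Df_A\ge c\,\Id .
\]
The constant $c>0$ and the bounds on the derivatives of each order are independent of $A$.

\emph{Step 3. A smooth operator.}
Write $\delta(M)=\dist(M,\Gamma)$. On the set $\{\delta<\rho/4\}$, take a partition of unity $(\varphi_k)$ subordinate to balls $B_\rho(A_k)$, $A_k\in\Gamma$, with bounded overlap and uniformly bounded derivatives. Put $f=\sum_k\varphi_kf_{A_k}$. On the support of $\varphi_k$ we have $|f_{A_k}|\le C\delta$. Hence, for some $\delta_1>0$,
\[
|f|\le C\delta,\qquad Df\ge\tfrac c2\Id\qquad\text{on }\{\delta\le\delta_1\}.
\]

Given $\eta>0$, mollify a slowly varying function of $\log\delta$ to obtain $\delta_2>0$ and a smooth $\varphi:\Sym^d\to[0,1]$, with bounded derivatives, such that
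\[
\varphi=1\text{ on }\{\delta\le\delta_2\},\qquad
\varphi=0\text{ on }\{\delta\ge\delta_1\},\qquad
|D\varphi|\le\eta/\delta .
\]
Let $G_1$ be the mollification of $G_0$ at scale $\delta_2$, and put
\[
G=\varphi f+(1-\varphi)G_1 .
\]
On the support of $D\varphi$ we have $|f-G_1|\le C\delta$, with $C$ independent of $\eta$. Therefore
\[
DG=\varphi Df+(1-\varphi)DG_1+O(\eta).
\]
For small $\eta$ this matrix is uniformly positive definite. All derivatives of $G$ of positive order are bounded, and $G=0$ on $\Gamma$.

By \eqref{eq:volume}, $\Sigma$ has measure zero, so $G(D^2u)=0$ almost everywhere in $B$. A function in $W^{2,p}_{\mathrm{loc}}$ with $p>d$ that satisfies a uniformly elliptic equation almost everywhere is a viscosity solution \cite{Lions}. Finally fix $A\in\Gamma$, and replace $u$ by $u-\frac12Ax\cdot x$ and $G$ by $G(A+\cdot)$, so that $G(0)=0$. A translation and a quadratic rescaling take $B$ to the unit ball.
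\end{proof}

\section{Scope of the results}

Theorem \ref{thm:main} concerns the regularity used in Stein's method, and gives no new rate in the central limit theorem. It shows that for general dominated nonlinear expectations, a Taylor expansion of the semigroup with locally bounded second derivatives may be unavailable on every open set, even for a polynomial test function.

The generator in Theorem \ref{thm:main} cannot be convex, by the Evans--Krylov theorem, so the theorem does not apply to sublinear expectations. We do not claim that it is positively homogeneous. In Theorem \ref{thm:dim} the ellipticity ratio tends to infinity as $\varepsilon\to0$, as it must by \cite{ASS}. The dimension $100$ comes from the room needed in \eqref{eq:inj} and \eqref{eq:avoid}. We have not tried to minimize it, and the argument does not decide the corresponding questions in low dimensions.

\end{document}
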